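\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title{Packings of polynomial density in arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the unit ball of every $d$-dimensional normed space has a linear image whose congruent copies pack $\RR^d$ with density at least
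\[\frac{1-\eps}{\sqrt d}.\]
The best previously known general bounds were of the form $2^{-d+o(d)}$. In particular, congruent ellipsoids can be packed exponentially more densely than spheres. Every convex body also has a linear image whose congruent copies cover $\RR^d$ with density at most $e$, independently of the dimension. The proofs iterate a channel-filling construction of Bezdek and Kuperberg inside the group of unipotent matrices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a convex body $K\subset\RR^d$, write $\delta_T(K)$ for the largest density of a packing by translates of $K$, and $\delta(K)$ for the largest density of a packing by congruent copies of $K$. If $K$ is centrally symmetric, a greedy argument gives $\delta_T(K)\geq2^{-d}$. All known improvements that apply to every such $K$ gain only a polynomial factor. Schmidt \cite{Schmidt} gained a factor of order $d$. Schildkraut \cite{Schildkraut} gained $(\frac12-o(1))d\log d$, extending the work of Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS} on the Euclidean ball $B^d$. For the ball itself, Klartag \cite{Klartag} reached order $d^2$, and order $d^2\log\log d$ is now known \cite{AGZ,GGS}. An exponential loss is unavoidable there, since Kabatjanski\u{\i} and Leven\v{s}te\u{\i}n \cite{KL} proved that
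\begin{equation}\label{eq:KL}
\delta(B^d)\leq2^{-(0.599-o(1))d}.
\end{equation}

The quantity $\delta_T$ does not change under linear maps, but $\delta$ can. For centrally symmetric bodies in the plane the two agree \cite{FT}. Bezdek and Kuperberg \cite{BK} discovered that, for every $d\geq3$, congruent copies of a suitable ellipsoid can be packed more densely than any lattice packing of balls. Further constructions are due to Wills \cite{Wills}, Sch\"urmann \cite{Schurmann}, and Donev, Stillinger, Chaikin, and Torquato \cite{DSCT}. To our knowledge, no ellipsoid in high dimension was known to pack with density greater than $2^{-d+o(d)}$. It is natural to ask whether exponential sparseness belongs to the shape of the ball, and so persists for all its linear images. We show that it does not, and that the same is true in every norm.

\begin{theorem}\label{thm:main} For every centrally symmetric convex body $K\subset\RR^d$ and every $\eps>0$, there is an invertible linear map $A$ such that
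\[\delta(AK)\geq\frac{1-\eps}{\sqrt d}.\]
\end{theorem}

Equivalently, every normed space carries a Euclidean structure in which rotated copies of the unit ball can be packed this densely. The rotations we use can all be taken as close to the identity as desired.

The method also applies to coverings. Let $\vartheta(K)$ be the least density of a covering of $\RR^d$ by congruent copies of $K$. Rogers \cite{Rogers} proved that $\vartheta(K)\leq(1+o(1))d\log d$, using translates only. Coxeter, Few, and Rogers \cite{CFR} proved that $\vartheta(B^d)\geq cd$, and for some bodies every covering by translates has density at least $cd\log d$ \cite{OpenAI}. G.~Fejes T\'oth and Kuperberg \cite{FTK} showed that, for $d\geq3$, every strictly convex body has an affine image which covers more thinly with rotations than by a lattice of translates. We obtain a bound independent of the dimension.

The next theorem needs neither symmetry nor a special choice of linear map. It holds for every body that is sufficiently eccentric. Recall that the \emph{John ellipsoid} of $K$ is the ellipsoid of largest volume inside $K$.

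\begin{theorem}\label{thm:general} For every $d\geq2$ and $\eps>0$ there is a number $\Lambda$ with the following property. Let $K\subset\RR^d$ be a convex body whose John ellipsoid has semi-axes $a_1,\ldots,a_d$ with $a_{i+1}\geq\Lambda a_i$ for all $i<d$. Then
\[\delta(K)\geq\frac{1-\eps}d\qquad\text{and}\qquad\vartheta(K)\leq e.\]
In particular, every convex body has a linear image satisfying both inequalities.
\end{theorem}

For ellipsoids the constants are better.

\begin{theorem}\label{thm:ellipsoid} For every $d\geq2$ there is a number $\Lambda$ such that every ellipsoid $E\subset\RR^d$ whose semi-axes satisfy $a_{i+1}\geq\Lambda a_i$ for all $i<d$ has
\[\delta(E)\geq\sqrt{\frac\pi{2d+2}}\qquad\text{and}\qquad\vartheta(E)\leq\sqrt{\frac{\pi e}2}<2.07.\]
\end{theorem}

By \eqref{eq:KL}, these ellipsoids pack exponentially more densely than any sphere packing. In the other direction, the density cannot approach $1$, however the dimension and the ellipsoid are chosen.

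\begin{proposition}\label{prop:upper} Every ellipsoid $E\subset\RR^d$ with $d\geq3$ satisfies $\delta(E)\leq0.993$.
\end{proposition}

These results have limits. They give no new bound on $\delta_T$, and hence none on sphere packing itself. The numbers $\Lambda$ produced by the proof are enormous, and we do not estimate them. We also do not know whether the best ellipsoid packing density tends to zero with $d$, although we suspect that $d^{-1/2}$ is its true order.

Our starting point is the idea of \cite{BK}, whose covering analogue appears in \cite{FTK}. A lattice packing of balls leaves empty channels. Long needles of the same volume fit into these channels, and a single linear map makes the balls and the needles congruent. In high dimension one such step gains only a bounded factor. The new ingredient here is a way to repeat it indefinitely. We work with the images of $K$ under the group $U$ of upper unitriangular matrices. Any finite set of these images can be made nearly congruent by one diagonal map. Moreover, $U$ contains maps that compress an \emph{entire packing} into needles pointing in a common direction. So the best packing can be inserted into the channels of a much simpler one. This gives a fixed-point inequality for the optimal density, in which all exponentially small quantities cancel.

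\subsection{Special cases}\label{sec:special}

\subsubsection*{Dimensions \texorpdfstring{$8$}{8} and \texorpdfstring{$24$}{24}} The proof of \cref{thm:ellipsoid} gives densities arbitrarily close to $\int_0^{\pi/2}\cos^dt\,dt$. This exceeds $0.429$ for $d=8$ and $0.253$ for $d=24$. The optimal sphere packings in these dimensions have densities $0.2536\ldots$ and $0.0019\ldots$ \cite{Viazovska,CKMRV}.

\subsubsection*{\texorpdfstring{$\ell_p$}{lp}-balls} For fixed $p>2$, Elkies, Odlyzko, and Rush \cite{EOR} found lattice packings of $\ell_p$-balls which are exponentially denser than $2^{-d}$, but still exponentially sparse. For weighted $\ell_p$-balls with rapidly growing weights, \cref{prop:channels} and \cref{lem:rotations} below give packings by congruent copies with density arbitrarily close to
\[\int_0^1(1-t^p)^{(d-1)/p}\,dt=(1+o(1))\,\Gamma(1+1/p)\,(p/d)^{1/p}.\]
For $p<2$, \cref{thm:main} gives a better bound for a different linear image.

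\subsubsection*{Few distinct scales} An exponential gain over $2^{-d}$ does not require $d$ different scales. Write $H(\sigma)=-\sigma\log_2\sigma-(1-\sigma)\log_2(1-\sigma)$.

\begin{theorem}\label{thm:scales} Fix an integer $m\geq2$. For every centrally symmetric convex body $K\subset\RR^d$ there is a positive diagonal matrix $A$, with at most $m$ distinct diagonal entries, such that
\[\delta(AK)\geq2^{-(1/m+H(1/m)+o(1))d},\]
where the $o(1)$ term tends to zero as $d\to\infty$, uniformly in $K$. If $K=B^d$, then $H(1/m)$ may be replaced by $\frac12H(1/m)$.
\end{theorem}

Thus five scales give density $2^{-0.93d}$ in every norm, for large $d$. Ellipsoids with three distinct axis lengths reach $2^{-0.80d}$. Those with five reach $2^{-0.57d}$, which is already more than \eqref{eq:KL} allows for spheres.

\section{Outline and proof sketch}\label{sec:outline}

We first describe the construction and state the three results on which it rests. We then deduce the theorems of the introduction from them.

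\subsection{Construction of the packing}\label{sec:constr} Suppose we have a packing $\cQ$ of density $f$ by translates of finitely many bodies $gK$ with $g\in U$.
\begin{enumerate}
\item Stack translates of $K$ in parallel columns, in a direction close to $e_1$. Let $s>0$ be the fraction of space occupied by the infinite cylinders around these columns. Let $\eta$ be the fraction of each cylinder that is filled.
\item Apply to $\cQ$ an element of $U$ which turns all of its bodies into very thin needles parallel to the columns. Keep the needles that miss the cylinders. Together with the columns, they form a packing of density about $s\eta+(1-s)f$.
\item Repeat until the density is close to the fixed point $\eta$. Then apply a diagonal map under which the finitely many shears we have used become nearly rotations.
\end{enumerate}
The fraction $s$ may be exponentially small, but this affects only the number of rounds. In contrast, $\eta$ is at least $1/d$ for every convex body.

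\subsection{Structure of the proof}\label{sec:structure} To prove \cref{thm:scales} at the same time, we allow $k$-dimensional columns. The other theorems use only $k=1$.

Fix $1\leq k<d$, and say that the index $j\in\{1,\ldots,d\}$ lies in block $b(j)=\lceil j/k\rceil$. Let $U$ be the group of matrices $I+X$ with $X_{ij}=0$ unless $b(i)<b(j)$. Its elements have determinant $1$. A positive diagonal matrix is \emph{$\Lambda$-graded} if its diagonal is constant on each block, and its value on each block is at least $\Lambda$ times its value on the preceding block. Write $\RR^d=\RR^k\times\RR^{d-k}$. Let $F$ be the first factor and $\pi$ the projection onto the second. Volumes are always taken in the appropriate dimension.

\begin{definition}\label{def:U} A \emph{$U$-copy} of $K$ is a set $x+gK$ with $x\in\RR^d$ and $g\in U$. Consider the ratio $n\vol(K)/\vol(Q)$, where $Q$ is a cube and $n$ is the size of a finite family of $U$-copies of $K$. Let $\delta_U(K)$ be its supremum over all cubes and all families that lie in $Q$ and have disjoint interiors. Let $\vartheta_U(K)$ be its infimum over all cubes and all families that cover $Q$.
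\end{definition}

Clearly $\delta_U(K)\leq1$ and $\vartheta_U(K)<\infty$. Tiling space by translates of $Q$ turns each such family into a periodic packing or covering of the same density, which uses only finitely many matrices $g$.

\begin{definition}\label{def:columns} Let
\[\eta(K)=\sup_X\frac{\rho(X)\vol(K)}{\vol(\pi K)}.\]
The supremum is over periodic discrete sets $X\subset F$ for which the translates $K+x$, $x\in X$, have disjoint interiors, and $\rho(X)$ is the number of points of $X$ per unit volume of $F$.

When $k=1$, let $P_\ell$ be the set of $z\in\pi K$ for which the chord $K\cap\pi^{-1}(z)$ has length at least $\ell$. The length of this chord is a concave function of $z$, so $P_\ell$ is convex. Let
\[\zeta(K)=\inf_{\ell>0}\frac{\vol(K)}{\ell\vol(P_\ell)}.\]
\end{definition}

When $k=1$ we may take $X=\ell_K\ZZ e_1$, where $\ell_K$ is the length of the longest chord of $K$ parallel to $e_1$. Hence
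\begin{equation}\label{eq:eta}
\eta(K)\geq\frac{\vol(K)}{\ell_K\vol(\pi K)}.
\end{equation}
The first two steps of the construction give the following proposition, which we prove in \cref{sec:channels}.

\begin{proposition}\label{prop:channels} Every convex body $K$ satisfies $\delta_U(K)\geq\eta(K)$. If $k=1$, then also $\vartheta_U(K)\leq\zeta(K)$.
\end{proposition}

The passage from shears to rotations is carried out in \cref{sec:rotations}.

\begin{lemma}\label{lem:rotations} Let $K_0$ be a convex body and let $\eps>0$. There are a number $\Lambda$ and a neighborhood $\mathcal N$ of $K_0$ in the Hausdorff metric such that, for every convex body $K\in\mathcal N$ and every $\Lambda$-graded matrix $A$,
\[\delta(AK)\geq\delta_U(K_0)-\eps\qquad\text{and}\qquad\vartheta(AK)\leq\vartheta_U(K_0)+\eps.\]
\end{lemma}

It remains to estimate $\eta$ and $\zeta$, which we do in \cref{sec:columns}.

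\begin{lemma}\label{lem:columns} Let $k=1$, and let $K\subset\RR^d$ be a convex body.
\begin{enumerate}[(a)]
\item We have $\eta(K)\geq1/d$.
\item We have $\zeta(K)\leq\big(\frac d{d-1}\big)^{d-1}<e$.
\item If $K$ is centrally symmetric, then some linear image $K'$ of $K$ has $\eta(K')\geq1/\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of \cref{thm:main}] The case $d=1$ is trivial. For $d\geq2$, take $k=1$ and let $K'$ be as in \cref{lem:columns}(c). By \cref{prop:channels}, $\delta_U(K')\geq1/\sqrt d$. Now apply \cref{lem:rotations} to $K_0=K'$, with $\eps/\sqrt d$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of \cref{thm:general}] Take $k=1$. Let $\mathcal K$ be the family of convex bodies $K_0$ with $B^d\subset K_0\subset dB^d$. It is compact in the Hausdorff metric. Choose $\eps'>0$ smaller than both $\eps/d$ and $e-(\frac d{d-1})^{d-1}$. Apply \cref{lem:rotations} with $\eps'$ to each member of $\mathcal K$, and pass to a finite subcover. Together with \cref{prop:channels} and \cref{lem:columns}(a,b), this gives a single $\Lambda$ such that
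\[\delta(AK')\geq\frac{1-\eps}d\qquad\text{and}\qquad\vartheta(AK')\leq e\]
for all $K'\in\mathcal K$ and all $\Lambda$-graded $A$.

Now let $K$ be as in the theorem. After a rigid motion, its John ellipsoid is $AB^d$, where $A=\operatorname{diag}(a_1,\ldots,a_d)$ is $\Lambda$-graded. John's theorem \cite{John} gives $A^{-1}K\in\mathcal K$, and the result follows.
\end{proof}

\subsection{Ellipsoids, and few scales}\label{sec:ellipsoids} Let $\omega_j$ denote the volume of $B^j$.

\begin{proof}[Proof of \cref{thm:ellipsoid}] Take $k=1$, and put
\[W_d=\frac{\omega_d}{2\omega_{d-1}}=\int_0^{\pi/2}\cos^dt\,dt.\]
This sequence is strictly decreasing and satisfies $W_dW_{d-1}=\pi/(2d)$. Therefore $\pi/(2d+2)<W_d^2<\pi/(2d)$. By \eqref{eq:eta},
\[\eta(B^d)\geq W_d>\sqrt{\frac\pi{2d+2}}.\]
For $\ell=2/\sqrt d$, the set $P_\ell$ is a ball of radius $\sqrt{1-1/d}$. Hence
\[\zeta(B^d)\leq W_d\sqrt d\,\Big(\frac d{d-1}\Big)^{(d-1)/2}<\sqrt{\frac{\pi e}2}.\]
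Both bounds are strict, so \cref{prop:channels} and \cref{lem:rotations} finish the proof.
\end{proof}

\begin{proof}[Proof of \cref{thm:scales}] Take $k=\lceil d/m\rceil$, so that there are at most $m$ blocks. Center $K$ at the origin. For $X\subset F$, the translates $K+x$ form a packing exactly when no nonzero difference of points of $X$ lies in the interior of $2K$. This holds exactly when the translates $(K\cap F)+x$ form a packing in $F$. Periodic packings come arbitrarily close to the optimal translative density, so
\begin{equation}\label{eq:fibre}
\eta(K)=\delta_T(K\cap F)\,\frac{\vol(K)}{\vol(K\cap F)\vol(\pi K)}.
\end{equation}
The first factor is at least $2^{-k}$. (The bound of \cite{Schildkraut} improves this by a factor of order $k\log k$.) Rogers and Shephard \cite{RS} proved that $\vol(K\cap F)\vol(\pi K)\leq\binom dk\vol(K)$, so the second factor is at least $2^{-H(k/d)d}$. For $K=B^d$ the second factor equals
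\[\frac{\omega_d}{\omega_k\omega_{d-k}}=\frac{\Gamma(\frac k2+1)\Gamma(\frac{d-k}2+1)}{\Gamma(\frac d2+1)}=2^{-(\frac12H(1/m)+o(1))d}.\]
Finally, \cref{prop:channels} and \cref{lem:rotations} give a graded matrix $A$ with $\delta(AK)\geq\eta(K)/2$.
\end{proof}

\section{Filling the channels: Proof of \texorpdfstring{\cref{prop:channels}}{Proposition 2.3}}\label{sec:channels}

We begin with the map that makes needles. Let $N$ be the shift defined by $(Nx)_j=x_{j+k}$ for $j\leq d-k$ and $(Nx)_j=0$ otherwise. For $t>0$, put
\[h_t=(I-tN)^{-1}\qquad\text{and}\qquad T_t=I-t^{-1}N^{\mathsf T}.\]
Since $b(j+k)=b(j)+1$, we have $h_t\in U$. The matrix $T_t$ has determinant $1$ and tends to $I$ as $t\to\infty$. The columns will be parallel to the kernel of $\pi T_t$.

\begin{lemma}\label{lem:needle} For every $y\in\RR^d$, we have $|\pi T_th_ty|\leq|y|/t$.
\end{lemma}

\begin{proof} Let $x=h_ty$. For $j\leq d-k$ we have $y_j=x_j-tx_{j+k}$, and so
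\[(T_tx)_{j+k}=x_{j+k}-x_j/t=-y_j/t.\qedhere\]
\end{proof}

\begin{proof}[Proof that $\delta_U(K)\geq\eta(K)$] Translate $K$ so that the origin is an interior point, and put $P=\pi K$. Fix a lattice $\Gamma\subset\RR^{d-k}$ such that the sets $2P+\gamma$, $\gamma\in\Gamma$, are disjoint. Let $s=\vol(P)/\det\Gamma>0$. Let $X\subset F$ be as in \cref{def:columns}, and write $\eta'=\rho(X)\vol(K)/\vol(P)$.

Fix $\eps\in(0,1/2)$ and a periodic packing $\cQ=\{x_i+g_iK\}$ of density $f$, in which the $g_i$ range over a finite subset of $U$. By \cref{lem:needle}, we may choose $t$ so large that $T=T_t$ and $h=h_t$ satisfy
\begin{equation}\label{eq:choice-pack}
TK\subset(1+\eps)K\qquad\text{and}\qquad\pi Th(g_iK)\subset-\eps P\quad\text{for all }i.
\end{equation}

\emph{The columns.} The bodies $(1+\eps)K+p$ with $p\in(1+\eps)X\times\Gamma$ have disjoint interiors. Indeed, those with the same $\Gamma$-coordinate form a dilate of the packing $K+X$, and the others have disjoint projections. By \eqref{eq:choice-pack}, $K+T^{-1}p\subset T^{-1}((1+\eps)K+p)$. So the translates $K+T^{-1}p$ form a periodic packing. Since $\det T=1$, its density is $(1+\eps)^{-k}s\eta'$. All these translates lie in
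\[C=\{y\in\RR^d:\pi Ty\in(1+\eps)P+\Gamma\}.\]

\emph{The needles.} Choose $w$ uniformly from a fundamental parallelepiped of $\Gamma$, and put
\[y_i=hx_i+T^{-1}(0,w).\]
The bodies $y_i+hg_iK$ are $U$-copies of $K$, because $U$ is a group. They form a translate of $h\cQ$, so they form a periodic packing of density $f$. Keep the $i$th body if
\[\pi Ty_i\notin(1+2\eps)P+\Gamma.\]
A body that meets $C$ has $\pi Ty_i\in(1+\eps)P+\eps P+\Gamma$ by \eqref{eq:choice-pack}, and so it is not kept. The point $\pi Ty_i=\pi Thx_i+w$ is uniformly distributed modulo $\Gamma$. Hence each body is kept with probability $1-(1+2\eps)^{d-k}s$.

\emph{Counting.} Let $Q$ be a cube whose side length tends to infinity, with everything else fixed. The column bodies inside $Q$ have total volume $((1+\eps)^{-k}s\eta'-o(1))\vol(Q)$. The needles which lie inside $Q$ for every value of $w$ have total volume $(f-o(1))\vol(Q)$. For some $w$, the number of these that are kept is at least its expectation. The column bodies and the kept needles have disjoint interiors. Therefore
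\[\delta_U(K)\geq(1+\eps)^{-k}s\eta'+\big(1-(1+2\eps)^{d-k}s\big)f.\]
Now let $\eps\to0$, $f\to\delta_U(K)$, and $\eta'\to\eta(K)$. The number $s$ depends on none of these, so
\begin{equation}\label{eq:fixed-point}
\delta_U(K)\geq s\,\eta(K)+(1-s)\,\delta_U(K).
\end{equation}
Since $s>0$, this gives $\delta_U(K)\geq\eta(K)$.
\end{proof}

\begin{proof}[Proof that $\vartheta_U(K)\leq\zeta(K)$] Here $k=1$. Fix $\ell>0$ such that $P=P_\ell$ has positive volume, and write $\zeta'=\vol(K)/(\ell\vol(P))$. Translate $K$ so that the origin is interior to $K$ and projects to an interior point of $P$. By the definition of $P$, the translates $K+\ell\ZZ e_1$ cover $\RR\times P$. Fix a lattice $\Gamma\subset\RR^{d-1}$ such that the sets $P+\gamma$ are disjoint, and let $s=\vol(P)/\det\Gamma>0$.

Fix $\eps\in(0,1/2)$ and a periodic covering $\cQ=\{x_i+g_iK\}$ of density $f$, using finitely many $g_i\in U$. Choose $t$ so large that $T=T_t$ and $h=h_t$ satisfy
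\begin{equation}\label{eq:choice-cover}
(1-\eps)K\subset TK\qquad\text{and}\qquad\pi Th(g_iK)\subset\eps P\quad\text{for all }i.
\end{equation}
The translates $K+T^{-1}p$ with $p\in(1-\eps)\ell\ZZ\times\Gamma$ have density $s\zeta'/(1-\eps)$. By \eqref{eq:choice-cover}, they cover
\[C=\{y\in\RR^d:\pi Ty\in(1-\eps)P+\Gamma\}.\]
Define $y_i$ as in the previous proof, so that the needles $y_i+hg_iK$ cover $\RR^d$. Discard the $i$th needle if $\pi Ty_i\in(1-2\eps)P+\Gamma$. By \eqref{eq:choice-cover}, a discarded needle lies in $C$. So the column bodies and the remaining needles still cover $\RR^d$. Each needle remains with probability $1-(1-2\eps)^{d-1}s$.

Let $Q$ be a large cube. Take the column bodies that meet $Q$, and the remaining needles among those that meet $Q$ for some value of $w$. Choose $w$ so that the number of the latter is at most its expectation. Letting the side length of $Q$ tend to infinity gives
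\[\vartheta_U(K)\leq\frac{s\zeta'}{1-\eps}+\big(1-(1-2\eps)^{d-1}s\big)f.\]
Letting $\eps\to0$ and $f\to\vartheta_U(K)$, we obtain $\vartheta_U(K)\leq s\zeta'+(1-s)\vartheta_U(K)$. Since $\vartheta_U(K)$ is finite, $\vartheta_U(K)\leq\zeta'$. Finally, take the infimum over $\ell$.
\end{proof}

\section{Turning shears into rotations: Proof of \texorpdfstring{\cref{lem:rotations}}{Lemma 2.4}}\label{sec:rotations}

A very small rotation, viewed in coordinates with very different scales, looks like a shear. The following lemma is the precise form of this familiar degeneration of the orthogonal group.

\begin{lemma}\label{lem:contraction} Let $g\in U$. For each $\Lambda$-graded matrix $A$ there is a rotation $R\in\mathrm{SO}(d)$ such that $R\to I$ and $A^{-1}RA\to g$ as $\Lambda\to\infty$, uniformly in $A$.
\end{lemma}

\begin{proof} The logarithm $X=\log g$ is a polynomial in $g-I$ with no constant term. So $X_{ij}=0$ unless $b(i)<b(j)$. Write $A=\operatorname{diag}(a_1,\ldots,a_d)$, and put
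\[Y=AXA^{-1},\qquad R=\exp(Y-Y^{\mathsf T}).\]
The matrix $Y-Y^{\mathsf T}$ is skew-symmetric, so $R\in\mathrm{SO}(d)$. For $\Lambda\geq1$ we have $|Y_{ij}|=|X_{ij}|a_i/a_j\leq|X_{ij}|/\Lambda$, so $R\to I$. Moreover,
\[A^{-1}RA=\exp\big(X-A^{-2}X^{\mathsf T}A^2\big).\]
The $(j,i)$ entry of $A^{-2}X^{\mathsf T}A^2$ is $X_{ij}a_i^2/a_j^2$, which has absolute value at most $|X_{ij}|/\Lambda^2$. Hence $A^{-1}RA\to\exp X=g$.
\end{proof}

\begin{proof}[Proof of \cref{lem:rotations}] We may assume that the origin is interior to $K_0$. Choose a periodic packing $\{x_i+g_iK_0\}$ of density at least $\delta_U(K_0)-\eps/2$. Choose also a periodic covering $\{x_i'+g_i'K_0\}$ of density at most $\vartheta_U(K_0)+\eps/2$. We may take all the $g_i$ and $g_i'$ from a finite set $S\subset U$.

For $g\in S$, let $R_g$ be given by \cref{lem:contraction}, and put $M_g=A^{-1}R_gA$. Fix $\tau\in(0,1)$. If $\Lambda$ is large and $K$ is close to $K_0$, then $M_gK$ is close to $gK_0$ in the Hausdorff metric. Since $S$ is finite, we may therefore arrange that
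\[(1-\tau)gK_0\subset M_gK\subset(1+\tau)gK_0\qquad\text{for all }g\in S.\]
Then the bodies $(1+\tau)x_i+M_{g_i}K$ form a packing, and the bodies $(1-\tau)x_i'+M_{g_i'}K$ form a covering. Their densities differ from the original densities by a factor of at most $(\frac{1+\tau}{1-\tau})^d$.

Now apply $A$, which does not change densities. Since $AM_gK=R_g(AK)$, we obtain a packing and a covering by congruent copies of $AK$. Taking $\tau$ small proves the lemma.
\end{proof}

\section{Bounding \texorpdfstring{$\eta$ and $\zeta$}{eta and zeta}: Proof of \texorpdfstring{\cref{lem:columns}}{Lemma 2.5}}\label{sec:columns}

Parts (a) and (b) are forms of classical inequalities for circumscribed and inscribed cylinders (see \cite{RS,Macbeath}). Part (c) uses John's position, in the manner of Ball's work on reverse isoperimetry \cite{Ball}. We include the short proofs.

For $0\leq\ell\leq\ell_K$, let $V(\ell)=\vol(P_\ell)$. Then $V(0)=\vol(\pi K)$ and
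\[\vol(K)=\int_0^{\ell_K}V(\ell)\,d\ell.\]
Chord length is concave, so $P_{\lambda\ell+(1-\lambda)\ell'}\supset\lambda P_\ell+(1-\lambda)P_{\ell'}$ for $\lambda\in[0,1]$. By the Brunn--Minkowski inequality, the function $v=V^{1/(d-1)}$ is concave on $[0,\ell_K]$. It is also nonincreasing and left-continuous.

\begin{proof}[Proof of \textup{(a)}] Concavity gives $V(\ell)\geq(1-\ell/\ell_K)^{d-1}V(0)$. Integrating, $\vol(K)\geq\ell_KV(0)/d$. Now use \eqref{eq:eta}.
\end{proof}

\begin{proof}[Proof of \textup{(b)}] Let $\ell_0>0$ maximize $\ell V(\ell)$. Then
\[v(\ell)\leq v(\ell_0)\,(\ell_0/\ell)^{1/(d-1)}\qquad(0<\ell\leq\ell_K),\]
with equality at $\ell_0$. It follows that $v$ lies below the tangent line to the right side at $\ell_0$. Indeed, if $v$ exceeded this line at some point, then by concavity it would exceed the line by a linear amount arbitrarily near $\ell_0$, contradicting the displayed inequality. Thus
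\[v(\ell)\leq v(\ell_0)\,\frac{d\ell_0-\ell}{(d-1)\ell_0}.\]
In particular $\ell_K\leq d\ell_0$, and
\[\vol(K)\leq V(\ell_0)\int_0^{d\ell_0}\Big(\frac{d\ell_0-\ell}{(d-1)\ell_0}\Big)^{d-1}d\ell=\Big(\frac d{d-1}\Big)^{d-1}\ell_0V(\ell_0).\qedhere\]
\end{proof}

\begin{proof}[Proof of \textup{(c)}] Center $K$ at the origin, and apply a linear map so that its John ellipsoid is $B^d$. By John's theorem \cite{John}, there are unit vectors $u_i\in\partial K$ and weights $c_i>0$ such that
\[\sum_ic_i\langle x,u_i\rangle^2=|x|^2\quad\text{for all }x,\qquad\sum_ic_i=d.\]
Since $B^d\subset K$, the body $K$ lies in the slab $|\langle x,u_i\rangle|\leq1$. So its longest chord parallel to $u_i$ has length $2$.

Let $n(x)$ be the outer unit normal at $x\in\partial K$, which is defined almost everywhere. As $B^d\subset K$, we have $\langle x,n(x)\rangle\geq1$. The divergence theorem then bounds the surface area of $K$ by $d\vol(K)$. The projection $K|u^\perp$ of $K$ along a unit vector $u$ has volume $\frac12\int_{\partial K}|\langle n,u\rangle|$. By the Cauchy--Schwarz inequality, $\sum_i(c_i/d)|\langle n,u_i\rangle|\leq1/\sqrt d$. Therefore
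\[\sum_i\frac{c_i}d\cdot2\vol(K|u_i^\perp)\leq\frac{d\vol(K)}{\sqrt d}=\sqrt d\,\vol(K).\]
So some $i$ satisfies $2\vol(K|u_i^\perp)\leq\sqrt d\,\vol(K)$. Rotate this $u_i$ to $e_1$ and use \eqref{eq:eta}.
\end{proof}

\section{An upper bound for ellipsoids: Proof of \texorpdfstring{\cref{prop:upper}}{Proposition 1.4}}\label{sec:upper}

We cut the packing by a random plane. The sections are ellipses of arbitrary shapes, but their areas are mostly comparable. This lets us use the following classical planar result of L.~Fejes T\'oth.

\begin{lemma}[{\cite{FT}; see also \cite[Chapter~3]{PA}}]\label{lem:FT} Suppose that $N$ planar convex bodies with disjoint interiors lie in a convex polygon with at most six sides. Then they can be enclosed in $N$ convex polygons which lie in that polygon, have disjoint interiors, and have at most $6N$ sides in total.
\end{lemma}

\begin{proof}[Proof of \cref{prop:upper}] It suffices to consider a periodic packing by congruent copies of $E$. Let $f$ be its density, and fix $\nu>0$.

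A convex $n$-gon containing an ellipse of area $a$ has area at least $a\frac n\pi\tan\frac\pi n\geq a(1+\frac{\pi^2}{3n^2})$. By the inequality of arithmetic and geometric means,
\[a\Big(1+\frac{\pi^2}{3n^2}\Big)+\nu(n-6)\geq\psi(a):=a+3\Big(\frac{\pi^2\nu^2a}{12}\Big)^{1/3}-6\nu.\]
So, by \cref{lem:FT}, if ellipses of areas $a_i$ are packed in a square, then $\sum_i\psi(a_i)$ is at most the area of the square.

Let $W$ be a two-dimensional subspace, and take a large cube with two edge directions spanning $W$. Apply the last inequality to the ellipsoids contained in the cube, in every plane parallel to $W$. Integrate over these planes, let the cube grow, and then average over a uniformly random $W$. By rotation invariance, every copy of $E$ makes the same contribution, and we obtain
\[f\cdot\EE\big[\psi(a)/a\big]\leq1.\]
Here $a$ is the area of $E\cap(x+W)$, where $x$ is uniform in $E$ and independent of $W$. Optimizing over $\nu$ gives
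\begin{equation}\label{eq:upper}
f\Big(1+\frac{\pi^2}{108}\,\kappa(1/a)\Big)\leq1,\qquad\text{where}\quad\kappa(Z)=\frac{(\EE Z^{2/3})^3}{(\EE Z)^2}.
\end{equation}

Write $E=\{x:|Mx|\leq1\}$, and let $w_1,w_2$ be an orthonormal basis of $W$. Then $a=\pi S/Y$. Here $Y=|Mw_1\wedge Mw_2|$, and $1-S$ is the squared distance from $Mx$ to the plane $MW$. Conditionally on $W$, the variable $S$ has the beta distribution with parameters $2$ and $\beta=(d-2)/2$. In particular, $S$ is independent of $Y$, and $\kappa(1/a)=\kappa(1/S)\kappa(Y)$.

For $q<2$ we have $\EE S^{-q}=\Gamma(2-q)\Gamma(2+\beta)/\Gamma(2-q+\beta)$. The log-convexity of the gamma function gives
\[\kappa(1/S)=\Gamma(4/3)^3\,\frac{\Gamma(2+\beta)\Gamma(1+\beta)^2}{\Gamma(4/3+\beta)^3}\geq\Gamma(4/3)^3>0.712.\]

To bound $\kappa(Y)$, generate $W$ as the span of independent standard Gaussian vectors $G_1$ and $G_2$. Then $Z=|MG_1\wedge MG_2|$ is the product of $Y$ and the independent variable $|G_1\wedge G_2|$. Each coordinate $L$ of $MG_1\wedge MG_2$ is bilinear in $(G_1,G_2)$, and so satisfies $\EE L^4\leq9(\EE L^2)^2$. The triangle inequality in $L^2$ gives $\EE Z^4\leq9(\EE Z^2)^2$. By independence and Jensen's inequality, also $\EE Y^4\leq9(\EE Y^2)^2$. Normalize so that $\EE Y^2=1$. H\"older's inequality gives
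\[1\leq(\EE Y)^{2/3}(\EE Y^4)^{1/3}\qquad\text{and}\qquad\EE Y\leq(\EE Y^{2/3})^{3/4}.\]
Hence $\kappa(Y)\geq(\EE Y)^2\geq1/9$. Substituting into \eqref{eq:upper},
\[f\leq\Big(1+\frac{0.712\,\pi^2}{972}\Big)^{-1}<0.993.\qedhere\]
\end{proof}

\end{document}
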